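# Augmentation representations for all U, and the augmentation polynomial

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gao associated a link group representation to each augmentation of the framed cord algebra, which is degree zero knot contact homology at $U=1$. We extend this construction to all values of $U$, all ranks and all coefficient rings, and prove a converse. The representations live on the complement of a closed braid and its axis, and their holonomy along the axis satisfies the augmentation equation of the unknot. We deduce that augmentation varieties of links are Lagrangian, and that the augmentation polynomial of every knot is defined. We also express one branch of this polynomial, to all orders, by HOMFLY-PT polynomials of cables. The linear term is a formula conjectured by Ng.

## 1. Introduction

Let $L=K_1\cup\dots\cup K_r$ be an oriented link. Its degree zero knot contact homology $HC_0(L)$ is a link invariant with distinguished units $\lambda_s,\mu_s$ $(1\le s\le r)$ and $U$ [EENS, Ng]. Setting $U=1$ gives the framed cord algebra. An *augmentation* is a unital ring homomorphism $HC_0(L)\to R$. We use the fully noncommutative version, so $R=\mathrm{Mat}_d(\Bbbk)$ gives representations of rank $d$.

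Let $V_L\subset(\mathbb C^*)^{2r+1}$ be the set of values $(\lambda,\mu,U)$ of complex augmentations. Write $\overline V_L$ for its Zariski closure, and $V_L(u)$, $\overline V_L(u)$ for the fibres over $U=u$. For a knot $K$, the *augmentation polynomial* $\mathrm{Aug}_K(\lambda,\mu,U)$ is the reduced equation of the top-dimensional part of $\overline V_K$. It is defined provided that this part is a hypersurface. The two-variable polynomial is defined likewise from $V_K(1)$.

### Previous results

For $U=1$, Ng [Ng] and Cornwell [Co] related augmentations of knots to knot group representations. Gao [G1] constructed a link group representation from every field-valued augmentation of a link, and proved that it is independent of the braid used. He later obtained a bijection with a class of simple sheaves [G2]. Berest, Eshmatov and Yeung [BEY] identified finite-dimensional modules over a category extending the cord algebra with perverse sheaves. All of these correspondences require $U=1$.

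For general $U$, Gaiotto, Kannagi and Sanjurjo [GKS] give a physical description of augmentation varieties by families of flat connections on punctured spheres. Webster and Zaimi [WZ] identify abelianized $HC_0$ with the classical limit of a HOMFLY-PT difference module. The further identification with colored HOMFLY-PT recursions remains conjectural there. Hock and Shadrin [HS] identify the augmentation curve with the HOMFLY-PT spectral curve for torus knots. Diogo and Ekholm [DE] prove that $\dim\overline V_K\ge2$ for every knot.

To my knowledge, the following were open in general:

* Ng's conjecture that the two- and three-variable augmentation polynomials are always defined [Ng, §5];
* the Lagrangian property of augmentation varieties of links at fixed $U$, observed in examples in [AENV];
* Ng's conjecture that the slope of $\mathrm{Aug}_K=0$ at $(\lambda,\mu)=(0,U)$ is given by the HOMFLY-PT polynomial [Ng, §5].

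### New results

Let $L$ be the closure of $\beta\in B_n$. The complement of $L$ and the braid axis in $S^3$ has fundamental group
$$\Gamma_\beta=\langle x_1,\dots,x_n,t\mid t^{-1}x_it=\beta(x_i)\rangle .$$
The $x_i$ are meridians of $L$. The commuting elements $t$ and $\delta=x_1\cdots x_n$ are a meridian and a longitude of the axis. Killing $t$ gives the link group $\pi_L$.

**Theorem A.**

(a) *Every augmentation $\epsilon$, with values in any ring $R$, defines a representation $\rho_\epsilon:\Gamma_\beta\to GL_n(R)$ satisfying*
$$(1-\rho(\delta))(1-\rho(t))=1-U.\tag{1}$$
*The map $\epsilon\mapsto\rho_\epsilon$ is injective. Its image is described in Proposition 4.*

(b) *If $U=1$, a canonical quotient of $\rho_\epsilon$ factors through $\pi_L$. When $R$ is a field, this quotient is Gao's augmentation representation.*

(c) *Let $\Bbbk$ be a field, $u\in\Bbbk\setminus\{0,1\}$ and $d\ge1$. Then $\epsilon\mapsto\rho_\epsilon$ induces a bijection between*

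* *augmentations with values in $\mathrm{Mat}_d(\Bbbk)$ and $U=u$, modulo the gauge group $GL_d(\Bbbk)^r$, and*
* *conjugacy classes of representations $\rho:\Gamma_\beta\to GL_{nd}(\Bbbk)$ satisfying (1) with $U=u$ and $\operatorname{rank}(1-\rho(x_i))\le d$ for all $i$.*

Let $K_s$ have $n_s$ strands and writhe $\omega_s$, and put $c_s=(\omega_s-n_s+1)/2\in\mathbb Z$. Ng's matrix $\hat A$ is recalled in §2.

**Theorem B.** *For every augmentation with values in a field $F$, the following holds in $K_2(F)\otimes\mathbb Q$:*
$$\sum_s\{\lambda_s,\mu_s\}=\begin{cases}0&\text{if }U=1,\\[2pt] \big\{U,\ (\det\hat A)^{-1}\prod_s\mu_s^{c_s+n_s}\big\}&\text{if }U\ne1.\end{cases}$$

**Theorem C.** *For every link $L$ and every $u\in\mathbb C^*$, both $\overline V_L(u)$ and the closure of $V_L(u)$ have dimension $r$ and are isotropic for $\Omega=\sum_s d\log\lambda_s\wedge d\log\mu_s$. The variety $\overline V_L$ has dimension $r+1$, and every fibre of its top-dimensional part is nonempty and Lagrangian. In particular, both augmentation polynomials are defined for every knot.*

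Normalize the HOMFLY-PT polynomial by $aH_{L_+}-a^{-1}H_{L_-}=(q-q^{-1})H_{L_0}$ and $H_{\rm unknot}=1$. For a knot put
$$p_K(U)=H_K(a=U^{-1/2},\,q=1)\in\mathbb Z[U^{\pm1}].$$
Let $K_{d,-1}$ be the cable representing $d$ Seifert longitudes minus one meridian, so that $K_{1,-1}=K$.

**Theorem D.** *For every knot $K$, the series*
$$\mu_K(\lambda)=U+(U-1)\sum_{d\ge1}p_{K_{d,-1}}(U)\,\lambda^d$$
*satisfies $\mathrm{Aug}_K(\lambda,\mu_K(\lambda),U)=0$. In particular, it is algebraic over $\mathbb C(\lambda,U)$.*

Ng defines $f(U)$ by requiring that the zeros of $\mathrm{Aug}_K$ near $(0,U,U)$ satisfy $\mu=U+f(U)\lambda+O(\lambda^2)$, and conjectures that $f=(U-1)p_K$. By Theorem D a branch with this slope always exists, so the formula holds whenever $f$ is defined. We do not claim that the branch through this point is unique.

**Sources of ideas.** Lemma 1 is the Killing–Coxeter identity, whose use with Stokes matrices and braid actions appears in [Bo]. Lemma 2 is a form of the description of Ng's braid action in [BEY]. Theorem B is modelled on the $K_2$ property of the $A$-polynomial [CCGLS], and a Lagrangian extension with a variable conjugate to $U$ is suggested in [DE]. Augmentations of braid satellites at $U=1$ were studied in [CH].

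## 2. The augmentation equations

Let $R$ be an associative ring with $1$. We regard $R^n$ as a right module of columns with basis $e_i$, and write $E_{ij}$ for the matrix units.

Let $C_n(R)$ be the set of matrices $M=P^{-1}N$, where $P$ is upper unitriangular and $N$ is lower triangular with invertible diagonal entries $\nu_i=\nu_i(M)$. This factorization is unique. Ng's generators $a_{ij}$ are the coordinates given by
$$P_{ij}=a_{ij}\quad(i<j),\qquad N_{ij}=a_{ij}\nu_j\quad(i>j).$$
For a central unit $U$, his matrices are
$$A=P-N=P(1-M),\qquad \hat A=UP-N=P(U-M).$$
The map $M\mapsto A$ is a bijection onto the matrices for which every $1-A_{ii}$ is invertible. Define a representation of the free group $F_n=\langle x_1,\dots,x_n\rangle$ by
$$\rho_M(x_i)=1-E_{ii}A,\qquad \rho_M(x_i)^{-1}=1+E_{ii}\nu_i^{-1}A .$$
Note that $\rho_M(x_i)e_i=e_i\nu_i$.

**Lemma 1.** *We have $\rho_M(\delta)=M$. Conversely, if $X_i\in GL_n(R)$ and $\operatorname{im}(1-X_i)\subset e_iR$ for all $i$, then $M=X_1\cdots X_n$ lies in $C_n(R)$ and $X_i=\rho_M(x_i)$.*

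*Proof.* Let $v'=\rho_M(x_1)\cdots\rho_M(x_n)v$. The $k$th factor changes only the $k$th coordinate, so
$$v'_k=v_k-\sum_{j\le k}A_{kj}v_j-\sum_{j>k}A_{kj}v'_j.$$
This says $Pv'=Nv$. For the converse, $X_i=1-E_{ii}A$ for a unique matrix $A$, and $1-A_{ii}$ is invertible because $X_i$ is. Now apply the first assertion. ∎

We recall Ng's braid action from [Ng, §3 and Appendix]. Evaluated at $M$, it gives a right action $M\mapsto M\cdot\beta$ on $C_n(R)$ and invertible matrices $\Phi^L_\beta(M)$ and $\Phi_\beta(M):=\Phi_\beta^R(M)$, natural in $R$, with
$$P(M\cdot\beta)=\Phi^L_\beta P\,\Phi_\beta,\qquad N(M\cdot\beta)=\Phi^L_\beta N\,\Phi_\beta.\tag{2}$$
These formulas and his chain rule give
$$M\cdot\beta=\Phi_\beta(M)^{-1}M\,\Phi_\beta(M),\qquad \Phi_{\beta\gamma}(M)=\Phi_\beta(M)\,\Phi_\gamma(M\cdot\beta).\tag{3}$$
For generators the matrices differ from the identity only in the block indexed by $k,k+1$. The blocks are
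$$\Phi^L_{\sigma_k}:\begin{pmatrix}-a_{k+1,k}&1\\1&0\end{pmatrix},\qquad
\Phi_{\sigma_k}:\begin{pmatrix}-P_{k,k+1}&1\\1&0\end{pmatrix},\qquad
\Phi_{\sigma_k^{-1}}:\begin{pmatrix}0&1\\1&-\nu_{k+1}^{-1}N_{k+1,k}\end{pmatrix}.\tag{4}$$

The Artin action on $F_n$ is $\sigma_k(x_k)=x_kx_{k+1}x_k^{-1}$, $\sigma_k(x_{k+1})=x_k$, with the other generators fixed. It fixes $\delta$. Write
$$\beta(x_i)=w_i\,x_{\pi(i)}\,w_i^{-1}.$$
The cycles of the permutation $\pi$ are the components of $L$. We make $w_i$ unique by requiring that $x_{\pi(i)}$ have exponent sum zero in it. Then $w_i^{\beta\gamma}=\beta(w_i^\gamma)\,w^\beta_{\pi_\gamma(i)}$.

**Lemma 2.** *With $\Phi=\Phi_\beta(M)$,*
$$\Phi e_i=\rho_M(w_i)e_{\pi(i)},\qquad \rho_M\circ\beta=\Phi\,\rho_{M\cdot\beta}\,\Phi^{-1},\qquad \nu_i(M\cdot\beta)=\nu_{\pi(i)}(M).$$

*Proof.* The first formula implies the other two. Indeed, put $X_i=\Phi^{-1}\rho_M(\beta(x_i))\Phi$. Then $\operatorname{im}(1-X_i)\subset e_iR$, $X_ie_i=e_i\nu_{\pi(i)}$ and $X_1\cdots X_n=M\cdot\beta$, so Lemma 1 applies.

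The first formula holds for $\sigma_k^{\pm1}$ by (4). If the lemma holds for $\beta$ and $\gamma$, then
$$\Phi_{\beta\gamma}(M)e_i=\Phi_\beta(M)\rho_{M\cdot\beta}(w_i^\gamma)e_{\pi_\gamma(i)}=\rho_M\big(\beta(w_i^\gamma)w^\beta_{\pi_\gamma(i)}\big)e_{\pi_\beta\pi_\gamma(i)},$$
so it holds for $\beta\gamma$. ∎

In particular, $\Phi_\beta(M)$ is the permutation matrix of $\pi$ when $M$ is scalar. For an invertible matrix $D=\mathrm{diag}(D_i)$ put $D_\pi=\mathrm{diag}(D_{\pi(i)})$. Lemmas 1 and 2 give
$$\rho_{DMD^{-1}}=D\rho_MD^{-1},\qquad \Phi_\beta(DMD^{-1})=D\,\Phi_\beta(M)\,D_\pi^{-1}.\tag{5}$$

Call the first strand of each component *leading*. Let $\Lambda$ be diagonal, with entry $\Lambda_i=\lambda_s\mu_s^{\omega_s}U^{-c_s}$ at the leading strand of $K_s$ and entries $1$ elsewhere. By the presentation of $HC_0(L)$ in [Ng, §3 and Appendix], an augmentation consists of:

* a central unit $U$;
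* units $\lambda_s,\mu_s$ with $\lambda_s\mu_s=\mu_s\lambda_s$;
* a matrix $M\in C_n(R)$ with $\nu_i=\mu_s$ for all strands $i$ of $K_s$,

subject to
$$A=\Lambda\,A(M\cdot\beta)\,\Lambda^{-1},\qquad \hat A=\Lambda\Phi^L_\beta A,\qquad A=\hat A\,\Phi_\beta\Lambda^{-1}.\tag{6}$$
The *gauge group* $(R^\times)^r$ acts by conjugating $M$ and $\Lambda$ by diagonal matrices that are constant on each component.

**Lemma 3.** *Put $T=\Lambda\Phi_\beta(M)^{-1}$. Then (6) is equivalent to*
$$MT=TM,\qquad(1-M)(1-T)=1-U.\tag{7}$$

*Proof.* Since $A$ determines $M$, the first equation of (6) says $M=\Lambda(M\cdot\beta)\Lambda^{-1}=TMT^{-1}$. The third says $AT=\hat A$. This is $(1-M)T=U-M$, which is the second equation of (7). By (2), the first equation of (6) also reads $\Lambda\Phi^L_\beta A=AT$. Thus the first and third imply the second. ∎

## 3. Proof of Theorem A

For an augmentation $\epsilon$, define
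$$\rho_\epsilon(x_i)=\rho_M(x_i),\qquad\rho_\epsilon(t)=T.$$
Since $M\cdot\beta=\Lambda^{-1}M\Lambda$, Lemma 2 and (5) give $\rho_M\circ\beta=T^{-1}\rho_MT$. Hence $\rho_\epsilon$ is a representation of $\Gamma_\beta$.

Put $\tau_i=tw_i$, so that $\tau_ix_{\pi(i)}\tau_i^{-1}=x_i$.

**Proposition 4.** *Fix a central unit $U\in R$. The map $\epsilon\mapsto\rho_\epsilon$ is a bijection from the augmentations with this value of $U$ to the representations $\rho:\Gamma_\beta\to GL_n(R)$ such that:*

(i) *$\operatorname{im}(1-\rho(x_i))\subset e_iR$ for all $i$;*

(ii) *$\rho(\tau_i)e_{\pi(i)}=e_i\Lambda_i$ for some units $\Lambda_i$, equal to $1$ for non-leading $i$;*

(iii) *relation (1) holds.*

*Proof.* By Lemma 1, (i) says that $\rho|_{F_n}=\rho_M$ with $M=\rho(\delta)$. By Lemma 2, (ii) then says that $\rho(t)\Phi_\beta(M)=\Lambda$. Since $t$ and $\delta$ commute, (iii) is then equivalent to (7).

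It remains to recover $\lambda_s$ and $\mu_s$ from such a $\rho$. Applying $x_i\tau_i=\tau_ix_{\pi(i)}$ to $e_{\pi(i)}$ gives $\nu_i\Lambda_i=\Lambda_i\nu_{\pi(i)}$. The non-leading indices show that $\nu_i$ has a constant value $\mu_s$ on each cycle. The leading index shows that $\mu_s$ commutes with the leading $\Lambda_i$, which then determines $\lambda_s$. ∎

Since (1) determines $U$, this proves (a).

For the leading strand $i$ of $K_s$, set
$$m_s=x_i,\qquad \ell_s=\tau_i\tau_{\pi(i)}\cdots\tau_{\pi^{n_s-1}(i)}.$$
These elements commute. They are the meridian and blackboard longitude of $K_s$. By (ii),
$$\rho_\epsilon(m_s)e_i=e_i\mu_s,\qquad\rho_\epsilon(\ell_s)e_i=e_i\lambda_s\mu_s^{\omega_s}U^{-c_s}.\tag{8}$$

*Proof of (b).* Each $\rho_M(x_i)$ fixes $\ker A$ pointwise. If $U=1$, then $AT=A$. So $\ker A$ is a subrepresentation, and $t$ acts trivially on $R^n/\ker A\cong\operatorname{im}A$. The induced action on the columns $A_j$ of $A$ is
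$$x_i\cdot A_j=A_j-A_iA_{ij}.$$
At $U=1$, the entries of $A$ are the values of the standard cords. This is exactly the meridian action on the column space defined in [G1, §2].

*Proof of (c).* By (5), gauge transformations conjugate $\rho_\epsilon$. Conversely, let $\rho$ be as in (c), acting on $V=\Bbbk^{nd}$, and put $V_i=\operatorname{im}(1-\rho(x_i))$. Since $u\neq1$, relation (1) makes $1-\rho(\delta)$ invertible. The identity
$$1-\delta=\sum_i(1-x_i)x_{i+1}\cdots x_n$$
gives $V=\sum V_i$. Counting dimensions, $V=\bigoplus V_i$ and $\dim V_i=d$.

We have $\rho(\tau_i)V_{\pi(i)}=V_i$. Choose a basis of $V_i$ for each leading $i$. Going backwards around each cycle, give each non-leading $V_i$ the basis transported from $V_{\pi(i)}$ by $\rho(\tau_i)$. The resulting bases of $V$ are exactly those in which $\rho$ satisfies (i)–(iii) over $\mathrm{Mat}_d(\Bbbk)$. Any two of them differ by a gauge transformation. Proposition 4 finishes the proof. ∎

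## 4. Proof of Theorem B

We use the following standard facts, writing $K_2$ additively.

* Commuting elements $X,Y$ of the elementary group $E(R)$ define $X\star Y\in K_2(R)$, the commutator of their lifts to the Steinberg central extension. It is natural in $R$ and invariant under conjugation. For diagonal matrices of determinant one, $X\star Y=\sum_j\{X_{jj},Y_{jj}\}$ [Mi, §8].
* For a field $F$, we have $K_2(F[y])=K_2(F)$ [Q]. By the transfer, $K_2(F)\otimes\mathbb Q\to K_2(\overline F)\otimes\mathbb Q$ is injective [Mi, §14].

We may therefore assume that $F$ is algebraically closed. For commuting invertible matrices put $\langle X,Y\rangle=\sum_j\{\xi_j,\eta_j\}$, summed over the joint eigenvalues $(\xi_j,\eta_j)$ with multiplicity.

**Step 1.** *For commuting $X,Y\in SL_m(F)$, we have $X\star Y=\langle X,Y\rangle$.*

Conjugate both matrices to upper triangular form, and multiply their $(i,j)$ entries by $y^{j-i}$. The resulting matrices in $E(F[y])$ still commute. Their star product lies in $K_2(F[y])=K_2(F)$, so it has the same value at $y=1$ and $y=0$. At $y=0$ both matrices are diagonal.

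**Step 2.** *In any central extension of $\Gamma_\beta$, the commutators of lifts satisfy*
$$[\tilde t,\tilde\delta]=\prod_s[\tilde\ell_s,\tilde m_s].\tag{9}$$

Lift $t$, and lift $F_n$ by a homomorphism. This also lifts each $\tau_i$. Define central elements $\zeta_i$ by $\tilde t\,\widetilde{\beta(x_i)}\,\tilde t^{-1}=\zeta_i\tilde x_i$. Multiplying these relations in order and using $\beta(\delta)=\delta$ gives $[\tilde t,\tilde\delta]=\prod_i\zeta_i$.

The same relations read $\tilde\tau_i\tilde x_{\pi(i)}\tilde\tau_i^{-1}=\zeta_i\tilde x_i$. Composing them around a cycle shows that $[\tilde\ell_s,\tilde m_s]$ is the product of the $\zeta_i$ over that cycle. This proves (9).

**Step 3.** For a finite-dimensional representation $\rho$ over $F$, put
$$\mathcal D(\rho)=\langle\rho(t),\rho(\delta)\rangle-\sum_s\langle\rho(\ell_s),\rho(m_s)\rangle .$$
This is additive under direct sums. If $\det\rho=1$, it vanishes, by Steps 1 and 2 applied to the pullback of the Steinberg extension. For a character $\chi$ we get $2\mathcal D(\chi)=\mathcal D(\chi\oplus\chi^{-1})=0$. Considering $\rho\oplus(\det\rho)^{-1}$ now gives $2\mathcal D(\rho)=0$ for every $\rho$.

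**Step 4.** Take $\rho=\rho_\epsilon$ and work modulo torsion, so that $\{\xi,\xi\}=0$ for all $\xi$. The meridian $m_s=x_i$ acts trivially on $F^n/e_iF$. Thus (8) gives
$$\langle\rho(\ell_s),\rho(m_s)\rangle=\{\lambda_s,\mu_s\}-c_s\{U,\mu_s\}.$$
Each joint eigenvalue $(\xi,\eta)$ of $(T,M)$ satisfies $(1-\xi)(1-\eta)=1-U$. If $U=1$, then $\xi=1$ or $\eta=1$, so $\{\xi,\eta\}=0$ and the theorem follows.

If $U\ne1$, then $\eta\neq1,U$ and $\xi=(U-\eta)/(1-\eta)$. In particular $\det\hat A=\det(U-M)\neq0$. The Steinberg relation gives
$$\{\xi,\eta\}=\{U-\eta,\eta\}=\{U,\eta\}+\{1-\eta/U,\,U\}=\Big\{U,\frac{\eta}{U-\eta}\Big\}.$$
Summing, $\langle T,M\rangle=\{U,\det M/\det\hat A\}$. Since $\det M=\prod_s\mu_s^{n_s}$, the equation $\mathcal D(\rho)=0$ is the assertion. ∎

## 5. Formal solutions and the proof of Theorem C

Let $S=\mathbb C[U^{\pm1}]$. Let $\mathcal O$ be a power series ring over $S$ in finitely many variables, and let $\mathfrak m$ be the ideal they generate. Fix any series $h\in U+xS[[x]]$.

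For $g\in\mathrm{Mat}_n(\mathfrak m)$, consider the equation
$$M=h\big(g\,\Phi_\beta(M)^{-1}\big),\qquad M\in U+\mathrm{Mat}_n(\mathfrak m)\subset C_n(\mathcal O).\tag{10}$$
If two matrices agree modulo $\mathfrak m^j$, the corresponding right sides agree modulo $\mathfrak m^{j+1}$. So (10) has a unique solution $M(g)$, and this solution is compatible with substitutions of variables. By (5),
$$M(DgD_\pi^{-1})=DM(g)D^{-1}$$
for every invertible complex diagonal matrix $D$.

Suppose the nonzero entries of $g$ are independent variables, and draw an arrow $i\to\pi(j)$ for each variable $g_{ij}$. A monomial is then a multiset of arrows. The equivariance above determines its net outflow at every vertex, which gives the following rule.

**Path rule.** *Every monomial in the $(i,j)$ entry of $M$ or $N(M)$ is a product of a directed path from $i$ to $j$ and directed cycles. For $N(M\cdot\beta)$ the same holds with a path from $\pi(i)$ to $\pi(j)$.*

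Now take $g=\mathrm{diag}(z_1,\dots,z_n)$, and let $Z_s$ be the product of the $z_i$ over the strands of $K_s$. Since $M$ commutes with $g\Phi_\beta(M)^{-1}$, we have $Mg=g(M\cdot\beta)$. Inverting the $z_i$ and using Lemma 2, we get
$$\nu_i(M)=\nu_i(M\cdot\beta)=\nu_{\pi(i)}(M).$$
So $\nu_i$ has a constant value $\mu_s$ on $K_s$. By the path rule, $\mu_s$ is a power series in $Z_1,\dots,Z_r$.

The series relevant to augmentations is
$$h_\circ(x)=\frac{U-x}{1-x}=U+(U-1)(x+x^2+\cdots).$$
For $h=h_\circ$, the matrices $M$ and $T=g\Phi_\beta(M)^{-1}$ satisfy (7). Choose a diagonal $D$, with Laurent monomials in the $z_i$ as entries, such that $\Lambda=DgD_\pi^{-1}$ has entry $Z_s$ at the leading strand of $K_s$ and entries $1$ elsewhere. By (5) and Lemma 3, the pair $(DMD^{-1},\Lambda)$ defines an augmentation with values in the domain $\mathcal O[(z_1\cdots z_n)^{-1}]$. It has
$$\lambda_s=Z_s\,\mu_s^{-\omega_s}U^{c_s}.\tag{11}$$
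We call it the *formal augmentation*.

**Proof of Theorem C.** *Isotropy.* Let $W\subset(\mathbb C^*)^{2r+1}$ be an irreducible subvariety in which $W\cap V_L$ is dense. Some irreducible variety $Y$ of complex augmentations dominates $W$. Its generic point is an augmentation with values in $F=\mathbb C(Y)$.

Apply to Theorem B the homomorphism $\{a,b\}\mapsto d\log a\wedge d\log b$ from $K_2(F)\otimes\mathbb Q$ to rational 2-forms on $Y$. In characteristic zero, pullback of forms along a dominant map is injective. We conclude that $\Omega=0$ on $W$ if $U$ is constant on $W$, and that $\Omega\wedge dU=0$ on $W$ in all cases. Hence the closure of $V_L(u)$ is isotropic, as is any component of $\overline V_L$ on which $U$ is constant.

Every remaining component of $\overline V_L(u)$ is a divisor $E$ in a component $W$ of $\overline V_L$ on which $U$ is nonconstant. Choose a divisor $\tilde E$ over $E$ in the normalization of $W$. At a general point of $\tilde E$ the normalization is smooth, and there is an analytic coordinate $y$ with $\tilde E=\{y=0\}$ and $U-u=y^e$ for some $e\geq1$. Then $\Omega\wedge dy=0$. So $\Omega$ vanishes on $\tilde E$, and hence on $E$.

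Thus $\overline V_L(u)$ is isotropic. It follows that $\dim\overline V_L(u)\le r$ and $\dim\overline V_L\le r+1$.

*Lower bounds.* The lowest term of $\lambda_s$ in (11) is $U^{c_s-\omega_s}Z_s$. Hence the $\lambda_s$ are algebraically independent over $S$. They remain algebraically independent over $\mathbb C$ after setting $U=u$.

By the Nullstellensatz, a polynomial vanishing on $V_L$ vanishes at every augmentation with values in a $\mathbb C$-algebra that is a domain. The same holds for $V_L(u)$ and augmentations with $U=u$. So the point $(\lambda,\mu,U)$ of the formal augmentation is generic in an irreducible subvariety $W_\circ\subset\overline V_L$ of dimension at least $r+1$. Its specialization at $U=u$ shows that $W_\circ$ meets the fibre over $u$, and that the closure of $V_L(u)$ has dimension at least $r$.

The bounds agree. Finally, $U$ is nonconstant on each component of dimension $r+1$. The nonempty fibres of such a component are therefore isotropic of pure dimension $r$, that is, Lagrangian. ∎

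## 6. Proof of Theorem D

Call $\beta$ *cyclic* if its closure is a knot. For cyclic $\beta$ and $g=\mathrm{diag}(z_1,\dots,z_n)$, the common value of the $\nu_i(M(g))$ is a power series in $Z=z_1\cdots z_n$. Denote it by
$$h^\beta(Z)=U\big(1+G_h(\beta)Z+O(Z^2)\big).$$
It can be computed with the scalar matrix $g=z$, for which $Z=z^n$.

We first show that $G_{h_\circ}(\beta)$ is a normalization of $p_K$. We then obtain the higher coefficients by cabling.

### 6.1. Conjugation and twists

Let $\theta_n=\sigma_1^{-1}\cdots\sigma_{n-1}^{-1}$, and let $\Delta_n^2=\theta_n^{-n}$ be the full twist.

**Lemma 5.** *Let $\beta\in B_n$ be cyclic.*

(a) *The series $h^\beta$ depends only on the conjugacy class of $\beta$.*

(b) *$G_h(\theta_n)=U^{-1}[x^n]h$, where $[x^n]$ denotes the coefficient of $x^n$.*

(c) *For $f\in\mathbb Z$, let $\tilde h\in U+xS[[x]]$ be the unique series with $\tilde h(x)=h(x\tilde h(x)^f)$. Then $G_h(\beta\Delta_n^{-2f})=U^{-nf}G_{\tilde h}(\beta)$.*

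*Proof.* We start with $g=z$ in each case.

(a) The solution $M$ satisfies $M\cdot\beta=M$. For $\alpha\in B_n$, formula (3) then gives
$$\Phi_{\alpha^{-1}\beta\alpha}(M\cdot\alpha)=\Phi_\alpha(M)^{-1}\Phi_\beta(M)\Phi_\alpha(M).$$
So $M\cdot\alpha$ solves (10) for $\alpha^{-1}\beta\alpha$. Its $\nu_i$ are a permutation of those of $M$.

(b) For $i<n$ we have $\theta_n(x_i)=x_{i+1}$, so $\Phi e_i=e_{i+1}$. Also $\Phi e_n\equiv e_1\pmod z$. Thus $T=z\Phi^{-1}$ satisfies $T^je_n=z^je_{n-j}$ for $j<n$, and $T^ne_n\equiv z^ne_n\pmod{z^{n+1}}$. Therefore
$$\nu_n=M_{nn}=h(T)_{nn}=U+([x^n]h)\,z^n+O(z^{n+1}).$$

(c) For $\Delta_n^{-2f}$ we have $w_i=\delta^{-f}x_i^f$, so $\Phi_{\Delta_n^{-2f}}(M)=M^{-f}\mathrm{diag}(\nu_i^f)$. Let $M$ solve (10) for $(\beta,\tilde h)$, and put $\mu=\tilde h^\beta(z^n)$. By (3), $\Phi_{\beta\Delta_n^{-2f}}(M)=\mu^fM^{-f}\Phi_\beta(M)$. Hence
$$M=h\big(z\Phi_\beta(M)^{-1}M^f\big)=h\big(z\mu^f\,\Phi_{\beta\Delta_n^{-2f}}(M)^{-1}\big).$$
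By uniqueness, $h^{\beta\Delta_n^{-2f}}(z^n\mu^{nf})=\mu$. Compare the coefficients of $z^n$. ∎

### 6.2. A skein relation

**Lemma 6.** *Let $I$ be a union of cycles of $\pi$, with sub-braid $\beta_I$, and let $V_I$ be the span of the $e_i$ with $i\in I$. If $M\in U+\mathrm{Mat}_n(\mathfrak m)$ preserves $V_I$, then $\Phi_\beta(M)$ restricts to the automorphism $\Phi_{\beta_I}(M|_{V_I})$ of $V_I$.*

*Proof.* Let $M_{>j}$ be the principal submatrix of $M$ on the indices greater than $j$. Since $PM$ is lower triangular,
$$(P_{jl})_{l>j}=-(M_{jl})_{l>j}\,M_{>j}^{-1}.$$
Expanding the inverse as a geometric series shows that $P_{ji}=0$ for $j\notin I$ and $i\in I$. So $P$ and $A=P(1-M)$ preserve $V_I$.

Thus $\rho_M(x_j)$ is the identity on $V_I$ for $j\notin I$. By Lemma 1, the remaining generators restrict to $\rho_{M|_{V_I}}$. For $i\in I$, deleting the letters $x_j$ with $j\notin I$ from $w_i$ gives the corresponding word of $\beta_I$. Apply Lemma 2. ∎

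**Lemma 7.** *Suppose the permutation of $\beta$ has exactly two cycles, $I'\ni k$ and $I''\ni k+1$, with sub-braids $\beta'$ and $\beta''$. Then*
$$G_h(\beta\sigma_k^{-1})-G_h(\beta\sigma_k)=G_h(\beta')\,G_h(\beta'').$$

*Proof.* Let $g$ have diagonal entries $z_i$ for $i\ne k,k+1$, the block $\begin{pmatrix}y_{11}&y_{12}\\y_{21}&y_{22}\end{pmatrix}$ in positions $k,k+1$, and zeros elsewhere. All these entries are independent variables. Let $M$ solve (10) for $\beta$, and put $M'=M\cdot\beta$. Let $Z'$ and $Z''$ be the products of the $z_i$ over $I'\setminus\{k\}$ and $I''\setminus\{k+1\}$.

The simple directed cycles are $y_{11}Z'$, $y_{22}Z''$ and $y_{12}y_{21}Z'Z''$. The only simple path from $\pi(k+1)$ to $\pi(k)$ is $Z''y_{21}$. When $y_{12}=y_{21}=0$, the path rule shows that $M$ preserves $V_{I'}$, and by Lemma 6 its restriction solves (10) for $\beta'$. Hence there are $\kappa,\kappa'\in S$ with
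$$\nu_k(M)\in h^{\beta'}(y_{11}Z')+y_{12}y_{21}Z'Z''(\kappa+\mathfrak m),\tag{12}$$
$$N_{k+1,k}(M')\in y_{21}Z''(\kappa'+\mathfrak m).\tag{13}$$

*We claim that $\kappa'=UG_h(\beta'')$.* To see this, set the rows of $g$ indexed by $I'$ equal to zero, and set $y_{21}=y_{22}$. Then $g=g_0J$, where $J=1+E_{k+1,k}$ and $g_0$ is diagonal and zero on $V_{I'}$.

The image of $g$ lies in $V_{I''}$, so $M$ preserves $V_{I''}$ by (10). By Lemma 6, $\Phi=\Phi_\beta(M)$ and its inverse preserve $V_{I''}$, and $M''=M|_{V_{I''}}$ solves (10) for $\beta''$ with parameter $g_0|_{V_{I''}}$. Since $J$ is the identity on $V_{I''}$,
$$M'=h(\Phi^{-1}g_0J)=J^{-1}h(J\Phi^{-1}g_0)J=J^{-1}M_0J,$$
where
$$M_0=h(\Phi^{-1}g_0)=U\oplus(M''\cdot\beta'')\quad\text{on }V_{I'}\oplus V_{I''}.$$

The factors of $M_0=P_0^{-1}N_0$ are also block diagonal, and they restrict to $1$ and $U$ on $V_{I'}$. Therefore
$$J^{-1}P_0J=P_0+(P_0-1)E_{k+1,k},\qquad J^{-1}N_0J=N_0+(N_0-U)E_{k+1,k}.$$
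Column $k+1$ of $P_0-1$ is supported in rows less than $k$, so the first matrix is upper unitriangular. The second is lower triangular. They are thus the factors of $M'$, and
$$N_{k+1,k}(M')=h^{\beta''}(y_{22}Z'')-U.$$
Comparison with (13) proves the claim.

Now let $M_\pm$ solve (10) for $\beta\sigma_k^{\pm1}$ with scalar parameter $z$. By (3), $M_\pm$ also solves (10) for $\beta$ with parameter
$$g_\pm=z\,\Phi_{\sigma_k^{\pm1}}(M_\pm\cdot\beta)^{-1}.$$
By (4), both $g_\pm$ are specializations of the general matrix $g$ above, with $z_i=y_{12}=y_{21}=z$.

For $g_+$ we have $y_{11}=0$, so (12) gives
$$\nu_k(M_+)=U+\kappa z^n+O(z^{n+1}).$$
For $g_-$ we have $y_{11}=z\,\nu_{k+1}^{-1}N_{k+1,k}$, evaluated at $M_-\cdot\beta$. By (13) and the claim, $y_{11}Z'=G_h(\beta'')z^n+O(z^{n+1})$. So (12) gives
$$\nu_k(M_-)=U+\big(\kappa+UG_h(\beta')G_h(\beta'')\big)z^n+O(z^{n+1}).$$
Subtract and divide by $U$. ∎

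**Proposition 8.** *If $\beta\in B_n$ has writhe $\omega$ and closes to a knot $K$, then*
$$G_{h_\circ}(\beta)=(1-U^{-1})\,U^{-(\omega+n-1)/2}\,p_K(U).$$

*Proof.* Denote the right side by $G^*(\beta)$. Suppose the knots $K_\pm$ differ at one crossing, whose smoothing is $K'\cup K''$ with linking number $l$. The formula of Lickorish and Millett [LM] for the lowest HOMFLY-PT coefficient of a link gives
$$p_{K_+}-Up_{K_-}=(1-U)U^{l}p_{K'}p_{K''}.$$
In Lemma 7, the writhe of $\beta\sigma_k^{\pm1}$ is $\omega(\beta')+\omega(\beta'')+2l\pm1$. Substituting shows that $G^*$ satisfies the relation of that lemma. It is also conjugation invariant.

We induct on $n$. Any crossing can be moved to the end of a braid word by conjugation. So Lemmas 5(a) and 7, with the induction hypothesis, show that $G_{h_\circ}-G^*$ is unchanged by crossing changes among cyclic $n$-braids.

Every cyclic braid can be turned into $\theta_n$ by conjugation and crossing changes. This is because $B_n/\langle\!\langle\sigma_k^2\rangle\!\rangle$ is the symmetric group, in which all $n$-cycles are conjugate. Finally, Lemma 5(b) gives $G_{h_\circ}(\theta_n)=1-U^{-1}=G^*(\theta_n)$. This also covers $n=1$. ∎

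### 6.3. Satellites

Let $\beta^{(d)}\in B_{nd}$ be obtained by replacing each strand of $\beta$ with $d$ blackboard-parallel strands. Regard $B_d\subset B_{nd}$ as the braids on the first $d$ strands.

**Lemma 9.** *For cyclic $\beta\in B_n$ and $\gamma\in B_d$, we have $h^{\beta^{(d)}\gamma}=(h^\beta)^\gamma$.*

*Proof.* Divide the $nd$ indices into $n$ consecutive blocks. Let $\mathbf x_i$ be the ordered product of the free generators in block $i$. Let $M\in C_{nd}(\mathcal O)$.

Apply Lemma 1 over the ring $\mathrm{Mat}_d(\mathcal O)$ to the matrices $\rho_M(\mathbf x_i)$. It shows that $M$ is also an element $\mathbf M$ of $C_n(\mathrm{Mat}_d(\mathcal O))$, and that $\rho_{\mathbf M}(x_i)=\rho_M(\mathbf x_i)$. The restriction of this matrix to the $i$th block of coordinates is $\nu_i(\mathbf M)$. By Lemma 1 in size $d$, the generators of block $i$ act on those coordinates by $\rho_{\nu_i(\mathbf M)}$. In particular, the scalar $\nu$'s of $M$ in block $i$ are those of the matrix $\nu_i(\mathbf M)$.

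The braid $\beta^{(d)}$ sends each generator of block $i$ to the corresponding generator of block $\pi(i)$, conjugated by $w_i(\mathbf x_1,\dots,\mathbf x_n)$. This word satisfies our exponent sum normalization. Lemma 2 and the preceding paragraph therefore give
$$\Phi_{\beta^{(d)}}(M)=\Phi_\beta(\mathbf M),\qquad \Phi_\gamma(M)=\mathrm{diag}\big(\Phi_\gamma(\nu_1(\mathbf M)),1,\dots,1\big).\tag{14}$$

Now take $\mathcal O=S[[z]]$. Let $Q$ be the $d\times d$ solution of
$$Q=h^\beta\big(z^n\Phi_\gamma(Q)^{-1}\big),$$
and put $Y=z\Phi_\gamma(Q)^{-1}$. In the solution of (10) for $\beta$ and $g=\mathrm{diag}(z_1,\dots,z_n)$, substitute the commuting $d\times d$ matrices $z_1=Y$ and $z_2=\dots=z_n=z$. We obtain a block matrix $\mathbf M$ with
$$\mathbf M=h\big(\mathrm{diag}(Y,z,\dots,z)\,\Phi_\beta(\mathbf M)^{-1}\big),\qquad \nu_i(\mathbf M)=\nu_i(\mathbf M\cdot\beta)=h^\beta(z^{n-1}Y)=Q.$$
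By (3) and (14), the argument of $h$ here is $z\,\Phi_{\beta^{(d)}\gamma}(M)^{-1}$. So $M$ solves (10) for $\beta^{(d)}\gamma$ with $g=z$. Its scalar $\nu$'s are those of $Q$, which equal $(h^\beta)^\gamma(z^{nd})$. ∎

### 6.4. Conclusion

Let $K$ be the closure of $\beta\in B_n$, with writhe $\omega$ and $c=(\omega-n+1)/2$. Put $h=h_\circ^\beta$, and define $\tilde h$ by $\tilde h(x)=h(x\tilde h(x)^\omega)$.

By (11), the formal augmentation satisfies $\mu=h(\lambda U^{-c}\mu^\omega)$. Hence $\mu=\tilde h(\lambda U^{-c})$. By the proof of Theorem C, this augmentation lies on a top-dimensional component of $\overline V_K$. Therefore $\mathrm{Aug}_K(\lambda,\mu,U)=0$, and it remains to compute $[\lambda^d]\mu$.

The blackboard framing of $K$ is $\omega$, so $K_{d,-1}$ is the closure of
$$\beta_d=\beta^{(d)}\,\theta_d\,\Delta_d^{-2\omega}.$$
Lemmas 9, 5(c) and 5(b) give, in turn,
$$G_{h_\circ}(\beta_d)=G_h(\theta_d\Delta_d^{-2\omega})=U^{-d\omega}G_{\tilde h}(\theta_d)=U^{-1-d(\omega-c)}\,[\lambda^d]\mu .$$

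On the other hand, $\beta_d$ has $nd$ strands and writhe
$$d^2\omega-(d-1)-\omega d(d-1)=d\omega-d+1.$$
Since $\omega-c=(\omega+n-1)/2$, Proposition 8 gives
$$G_{h_\circ}(\beta_d)=(1-U^{-1})\,U^{-d(\omega-c)}\,p_{K_{d,-1}}(U).$$
Comparing the two expressions, $[\lambda^d]\mu=(U-1)\,p_{K_{d,-1}}(U)$. This proves Theorem D. ∎

**Examples.** For the unknot all the cables are trivial. So $\mu_K=(U-\lambda)/(1-\lambda)$, which is the root of $U-\lambda-\mu+\lambda\mu$. For the right-handed trefoil [Ng],
$$\mathrm{Aug}_K=(U^3-\mu U^2)+(-U^3+\mu U^2-2\mu^2U+2\mu^2U^2+\mu^3U-\mu^4U)\lambda+(\mu^4-\mu^3)\lambda^2 .$$
Its branch through $(0,U)$ is
$$\mu=U+(U-1)\big[(2U-U^2)\lambda+(-5U+17U^2-15U^3+4U^4)\lambda^2+\cdots\big].$$
The two coefficients displayed in the bracket are $p_K$ and $p_{K_{2,-1}}$.
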